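# Polynomial bounds in Tate's theorem with finite coefficients, and isogeny estimates in characteristic p

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zarhin proved that, for abelian varieties over a finite field, every homomorphism $A[n]\to B[n]$ comes from a homomorphism $A\to B$ up to a factor independent of $n$. We bound this factor polynomially in the Faltings height over every finitely generated field of characteristic $p$, under an integrality condition that is automatic if $p\nmid n$ or the field is finite. We also prove, with no restriction at $p$, the characteristic $p$ analogues of the isogeny and endomorphism estimates of Masser and Wüstholz.

## 1. Introduction

### Known results

Let $A,B$ be nonzero abelian varieties over a field $K$. Homomorphisms are defined over $K$ unless stated otherwise. Zarhin [Z3, Theorems 4.1, 4.2] proved that if $K$ is finite, there is an integer $r\ge1$ with the following property.

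> For every $n$ and every homomorphism of group schemes $u:A[n]\to B[n]$, some $\psi\in\operatorname{Hom}(A,B)$ agrees with $u$ on $A[n/(n,r)]$.

The best results known to me are these.

* **Finite fields.** The obstruction to lifting $u$ lies in $\operatorname{Ext}^1(A,B)$. Milne's formula [Mi] therefore allows $r\le(16q)^{\dim A\dim B}$ over $\mathbf F_q$.
* **Finitely generated fields of characteristic $p$.** For $p\nmid n$, the existence of $r$ follows from work of Zarhin and Mori; see [Z1, Z2]. For the $p$-part it follows from de Jong's theorem [dJ]; see D'Addezio [DA] and Skorobogatov [Sk]. These results give no bound for $r$.
* **Number fields.** Masser and Wüstholz [MW1, MW2] bounded $r$, the discriminant of the endomorphism ring and the minimal degree of an isogeny polynomially in the height. Gaudron and Rémond [GR] give much sharper bounds. The proofs use complex periods.
* **Function fields of curves.** For elliptic curves there are isogeny estimates [GP] and a uniform Frey–Mazur theorem [Sa]. In higher dimension, [GLP] studies the variation of height under isogeny. I know of no previous bounds of Masser–Wüstholz type in characteristic $p$ and arbitrary dimension.

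Recently Xie and Yang [XY] deduced Faltings' isogeny theorem from Tate's theorem by equidistribution of torsion points. Yap [Y] asked whether that approach can be made quantitative enough to give Masser–Wüstholz bounds. We obtain such bounds in characteristic $p$.

### New results

Write a finitely generated field of characteristic $p$ as $K=k(S)$. Here $k$ is finite and $S$ is a normal, geometrically integral projective $k$-variety, possibly a point. Fix an ample, globally generated line bundle $\mathcal O(1)$ on $S$, which defines degrees of divisors.

Put $\omega_A=\det\operatorname{Lie}(A)^*$. Let $w$ be an extension to $\bar K$ of a discrete valuation of $K$. Over a finite extension of $K$, $A$ has a semi-abelian model $\mathcal A_w$ at $w$. Define $w$ on $\omega_A\otimes\bar K$, and on its tensor powers, by giving valuation zero to a generator of $\omega_{\mathcal A_w}$. The *stable Faltings height* is
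$$h(A)=\sum_Z\operatorname{ord}_Z(\eta)\deg Z\qquad(0\ne\eta\in\omega_A),$$
where $Z$ runs over the prime divisors of $S$.

We use three more definitions.

* A closed point $s\in S$ is *good* for $A$ if $S$ is smooth at $s$ and $A$ extends to an abelian scheme over $\mathcal O_{S,s}$.
* $\operatorname{disc}(A)=|\det\operatorname{Tr}(\alpha_i\alpha_j)|$, where $(\alpha_i)$ is a basis of $\operatorname{End}(A)$ and $\operatorname{Tr}$ is the trace on the Tate module $V_\ell A$.
* A homomorphism $u:A[n]\to B[n]$ is *$p$-integral* if its $p$-primary part $A[p^a]\to B[p^a]$ extends to $\mathcal A_w[p^a]\to\mathcal B_w[p^a]$ for every $w$ above a prime divisor of $S$.

Every $u$ is $p$-integral if $p\nmid n$ or if $K$ is finite.

**Theorem A.** *Put $g=\dim A+\dim B$ and $h=h(A)+h(B)$. Let $s$ be good for $A$ and $B$, with residue field of order $Q$. There is an effectively computable $C(g)$, depending only on $g$, such that the following hold with*
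$$\Xi=C(g)\bigl(Q(1+h)\bigr)^{(17g)^8}.$$

1. *There is an integer $1\le r\le\Xi$ such that, for every $n$ and every $p$-integral $u:A[n]\to B[n]$, some $\psi\in\operatorname{Hom}(A,B)$ agrees with $u$ on $A[n/(n,r)]$.*
2. *$\operatorname{disc}(A\times B)\le\Xi$.*
3. *If $A$ and $B$ are isogenous, there is an isogeny $A\to B$ of degree at most $\Xi^g$.*
4. *Taking $B=A$, the Galois module $A[\ell]$ is semisimple for every prime $\ell>\Xi$.*

**Theorem B.** *If $K$ is a global function field of genus $\gamma$ with constant field $\mathbf F_q$, then (1)–(4) hold for all $A,B$ with*
$$\Xi=\bigl(q(1+\gamma+h)\bigr)^{\kappa(g)},$$
*where $\kappa(g)$ depends only on $g$.*

Zarhin's theorem is the case $\dim S=0$ of Theorem A(1). What is new is the bounds for $\dim S>0$. All characteristics, including 2, are allowed, and there is no ordinarity, semistability or polarization hypothesis. The polynomial dependence on $Q$ and $h$ in Theorem A is necessary (§7), but the exponent is not optimized. I do not obtain a bound in (1) for homomorphisms that fail to be $p$-integral.

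### Method

As in [MW1], we bound the degree of a minimal abelian subvariety. In place of a complex period we use an abelian subvariety of one special fibre. The main estimate, Theorem 4.1, comes from an interpolation determinant of theta values at torsion points.

The use of Moret-Bailly's key formula in such estimates goes back to Bost [Bo]. Our lifting by Frobenius is a form of Drinfeld's rigidity trick. Passing from a special fibre to the generic fibre through torsion points is also the principle of [XY] and [Y].

## 2. Preliminaries

The letter $c$ denotes effectively computable positive constants that depend only on the dimension under consideration.

For a polarized abelian variety $X$ with Rosati involution $\dagger$, put $|\alpha|^2=\operatorname{Tr}(\alpha^\dagger\alpha)$. This is a submultiplicative Euclidean norm on $\operatorname{End}(X)_{\mathbf R}$. Nonzero endomorphisms have $|\alpha|\ge1$ and $\deg\alpha\le|\alpha|^{2\dim X}$. If the polarization is principal, $\dagger$ preserves $\operatorname{End}(X)$, so $\operatorname{disc}(X)$ is the Gram determinant of this lattice.

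Let $L$ be the ample class of the polarization. For an abelian subvariety $Y$ of dimension $y>0$, put
$$\chi(Y)=\frac{L^y\cdot Y}{y!},\qquad \mu(Y)=\max_{Y'\subsetneq Y}\left(\frac{\chi(Y)}{\chi(Y')}\right)^{1/(y-\dim Y')}.$$
Here $Y'$ runs over geometric abelian subvarieties and $\chi(0)=1$. Thus $1\le\chi(Y)\le\mu(Y)^y$.

We use the following known results.

**(F1) Heights** [MB, Chs. IX, XI]. The height is nonnegative, additive in products, and invariant under duality and under isogenies of degree prime to $p$. (For $\dim S>1$, restrict to a general complete intersection curve.) It is unchanged by extending $k$. Normalizing $S$ in a finite extension $K'$ and pulling back $\mathcal O(1)$ multiplies it by at most $[K':K]$.

**(F2) Zarhin's trick** [Z3, Theorem 3.1]. The variety $(A\times A^\vee)^4$ has a principal polarization over $K$.

**(F3) Key formula** [FC, Theorem I.5.1]. Let $\pi:\mathcal X\to T$ be an abelian scheme, and $\mathcal L$ a symmetric rigidified line bundle defining a principal polarization. Then $(\pi_*\mathcal L)^{2}\otimes\omega_{\mathcal X}$ is torsion in $\operatorname{Pic}T$.

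**(F4) Koecher's principle** [FC, Ch. IV and §V.1]. Let $g\ge2$ and $\ell\ge3$. Let $\mathsf M$ be the moduli scheme over $\mathbf Z[1/\ell,\zeta_\ell]$ of principally polarized abelian $g$-folds with symplectic level $\ell$ structure. Every section of $\omega^j$ on $\mathsf M$ extends to a toroidal compactification. Its values therefore have nonnegative valuation with respect to semi-abelian models.

**(F5) Milne's formula** [Mi, Theorem 3]. If $X/\mathbf F_Q$ has dimension $g$ and Frobenius eigenvalues $a_i$, then
$$\#\operatorname{Ext}^1(X,X)\cdot\operatorname{disc}(X)=Q^{g^2}\prod_{a_i\ne a_j}|1-a_i/a_j|\le(16Q)^{g^2}.$$

**(F6)** If $\ell\ge3$ is prime to $p$, then over $K(X[\ell])$ all geometric endomorphisms of $X$ are defined [Si], and $X$ is semistable (Raynaud's criterion).

## 3. Three lemmas

Let $X/K$ be principally polarized, of dimension at least 2. In this section and the next, $k$ may be any perfect field of characteristic $p$.

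Over $\bar K$, choose a symmetric rigidified line bundle $L$ defining the polarization, and $0\ne\theta\in H^0(L)$. If $Nx=0$, the rigidified isomorphism $[N]^*L\simeq L^{N^2}$ trivializes $(x^*L)^{N^2}$. Choose an $N^2$-th root $\epsilon_x\in x^*L$ of this trivialization. Up to a root of unity it is independent of all choices, including $N$. Put $\vartheta(x)=\theta(x)/\epsilon_x\in\bar K$.

**Lemma 3.1.** *There is $0\ne\eta\in\omega_X\otimes\bar K$ such that, for every extension $w$ to $\bar K$ of a discrete valuation of $K$:*

(a) *$2w(\vartheta(x))+w(\eta)\ge0$ for every torsion point $x$;*

(b) *if $X$ has good reduction at $w$ and $a\in\bar K$ satisfies $2w(a)=w(\eta)$, then $a\theta$ generates the sections of the rigidified extension of $L$ to the model.*

*Proof.* Take $\mathsf M$ as in (F4), with $p\nmid\ell$ and universal family $\pi:\mathcal X\to\mathsf M$. The symmetric rigidified line bundles inducing the polarization are parametrized by a torsor $\mathsf N\to\mathsf M$ under $\mathcal X^\vee[2]$. Let $\mathcal L$ be the universal bundle and $\mathcal F=\pi_*\mathcal L$. By (F3), we can fix a trivialization of $(\mathcal F^2\otimes\omega)^j$ on $\mathsf N$ for some $j\ge1$.

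A level structure makes $(X,L)$ a point of $\mathsf N$. Choose $\eta$ so that $(\theta^2\otimes\eta)^j=1$ under the trivialization. At a place of good reduction this point of $\mathsf N$ is integral, which gives (b).

The scheme $\mathsf N\times_{\mathsf M}\mathcal X[N]$ is finite locally free over $\mathsf M$. On it, the $2jN^2$-th power of the evaluation map $\mathcal F\to x^*\mathcal L$ is a section of $\mathcal F^{-2jN^2}\simeq\omega^{jN^2}$. Its value at $(X,L,x)$ is $(\vartheta(x)^2\eta)^{jN^2}$. The coefficients of its characteristic polynomial over $\mathsf M$ are sections of powers of $\omega$. Their values are $w$-integral by (F4), hence so is this root. This proves (a). ∎

The next lemma is a standard zero estimate in the style of Masser–Wüstholz and Philippon. We include a proof valid in characteristic $p$.

**Lemma 3.2.** *Let $Y$ be an abelian variety of dimension $y>0$ over $\bar K$, with ample line bundle $L$. Suppose $p\nmid n$ and a nonzero section of $L^D$ vanishes on $Y[n]$. Then $n^2\le3yD\mu(Y)$.*

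*Proof.* Let $Z$ be the divisor of the section, and embed $Y$ by $L^{3D}$. By the theorem of the square, $(Z+x)+(Z+a)+(Z-x-a)$ is a hyperplane section. As $a$ varies, these sections cut out the set $Z+x$. So any intersection of translates of $Z$ is, as a set, a linear section of $Y$. By Bézout's inequality [F, Example 12.3.1], the degrees of its irreducible components sum to at most $(3D)^y\,y!\,\chi(Y)$.

The set $W=\bigcap_{x\in Y[n]}(Z-x)$ contains $0$ and is stable under $Y[n]$. Let $U$ be a component of maximal dimension. Let $Y'\subsetneq Y$ be the reduced identity component of its stabilizer, of dimension $y'$. Consider
$$W'=\{a:a+U\subset W\}=\bigcap_{u\in U}(W-u).$$
For $a\in W'$, the translate $a+U$ is one of the finitely many components of $W$. Hence $W'$ is a finite union of cosets of $Y'$. It contains $Y[n]$, so there are at least $n^{2(y-y')}$ cosets. Therefore
$$n^{2(y-y')}(3D)^{y'}\,y'!\,\chi(Y')\le(3D)^y\,y!\,\chi(Y).$$
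Since $y!/y'!\le y^{y-y'}$, the lemma follows. ∎

**Lemma 3.3.** *Abelian subvarieties of a polarized abelian variety satisfy $\chi(T_1+T_2)\le c\,\chi(T_1)\chi(T_2)$.*

*Proof.* On $T_1\times T_2$, let $M=L\boxtimes L$ and let $N$ be the pullback of $L$ by addition. The class $2M-N$ is the pullback of $L$ by subtraction, so it is nef. With $t=\dim(T_1+T_2)$ and $t'=\dim(T_1\times T_2)$,
$$t!\,\chi(T_1+T_2)\le N^tM^{t'-t}\le2^tM^{t'}=2^t\,t'!\,\chi(T_1)\chi(T_2).\qquad∎$$

## 4. The specialization inequality

In this section $k$ is algebraically closed and $\dim S\ge1$. Let $(X,\lambda)$ be principally polarized, of dimension $g\ge2$, with all geometric endomorphisms defined over $K$. Then all its abelian subvarieties are defined over $K$.

Let $s$ be good for $X$. Write $(\mathcal O,\mathfrak m)$ for the local ring at $s$, $v$ for the $\mathfrak m$-adic order valuation of $K$, and $\mathcal X/\mathcal O$ for the model. Endomorphisms of $X$ extend to $\mathcal X$ [FC, Proposition I.2.7]. Reduction at any extension of $v$ identifies the prime-to-$p$ torsion of $X$ with that of $X_s$, compatibly with endomorphisms.

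For an abelian subvariety $i:Y\hookrightarrow X$, the Rosati-symmetric projector onto $Y$ is
$$e_Y=i\,(i^\vee\lambda i)^{-1}i^\vee\lambda.$$
Since $\deg(i^\vee\lambda i)=\chi(Y)^2$, we have $\chi(Y)^2e_Y\in\operatorname{End}(X)$. Let $Y_s\subset X_s$ be the image of the specialization of this endomorphism. Reduction identifies $V_\ell Y$ with $V_\ell Y_s$. It also identifies $Y[n]$ with $Y_s[n]$ for $n$ prime to $p\chi(Y)$.

The flat closure of $Y$ over the valuation ring of $v$ contains $Y_s$, after extension of scalars, in its special fibre. Degree is constant in flat families, so
$$\chi(Y_s)\le\chi(Y).\tag{4.1}$$

Fix a power $P\ge1$ of $p$ with $P>h(X)$.

**Theorem 4.1.** *Let $0\ne Y\subset X$ and $T\subset Y_s$ be abelian subvarieties, of dimensions $y$ and $t$. Then*
$$\chi(Y)\le2P^t\,\chi(T)\,\bigl(12y\,\mu(Y)\bigr)^{y-t}.$$

*Proof.* Take $L,\theta,\eta$ as in §3.

**Step 1: the evaluation map.** Choose a large integer $m$ prime to $p$. By Bertrand's postulate there is a prime $n$ with
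$$3ym^2\mu(Y)<n^2\le12ym^2\mu(Y).\tag{4.2}$$
For $m$ large, $n\nmid p\chi(Y)$, and every section of $[m]^*L\simeq L^{m^2}$ on $Y$ extends to $X$. By Lemma 3.2, the map
$$\operatorname{ev}:H^0(X_{\bar K},[m]^*L)\longrightarrow\bigoplus_{x\in Y[n]}x^*[m]^*L$$
has rank $R=m^{2y}\chi(Y)$.

**Step 2: a determinant that is integral everywhere.** Let $\tau_z$ denote translation by $z$. As $z$ runs over $X[m]$, the bundle $\tau_z^*L\otimes L^{-1}$ runs over $X^\vee[m]$. Let
$$\iota_z:[m]^*\tau_z^*L\xrightarrow{\ \sim\ }[m]^*L$$
be the isomorphism sending $\epsilon_z$ to $\epsilon_0$ at the origin. Since $[m]_*[m]^*L\simeq\bigoplus_z\tau_z^*L$, the sections $\theta_z=\iota_z([m]^*\tau_z^*\theta)$ form a basis of $H^0([m]^*L)$.

At a torsion point $x$, the map $\iota_z$ sends $\epsilon_{mx+z}$ to a root of unity times $\epsilon_{mx}$. Indeed, let $N$ kill $x$ and $z$. The identity $[N]\tau_z=[N]$ gives an isomorphism $[m]^*\tau_z^*L^{N^2}\simeq[m]^*L^{N^2}$ that respects the canonical trivializations at $0$ and at $x$. Comparison at $0$ shows that it equals $\iota_z^{N^2}$ up to a root of unity.

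In the bases $(\theta_z)$ and $(\epsilon_{mx})$, the entries of $\operatorname{ev}$ are therefore roots of unity times $\vartheta(mx+z)$. Let $\delta$ be a nonzero $R\times R$ minor, and put $\Delta=\delta^2\eta^R$. Lemma 3.1(a) gives
$$w(\Delta)\ge0\quad\text{for every }w.\tag{4.3}$$

**Step 3: vanishing above $s$.** Put $R_0=n^{2(y-t)}m^{2t}P^t\chi(T)$. We claim that
$$w(\Delta)\ge2P(R-R_0)\quad\text{for every }w\text{ extending }v.\tag{4.4}$$

Let $V$ be the valuation ring of $w$ in a sufficiently large finite extension of $K$. Let $\mathcal L$ be the rigidified extension of $L$ to $\mathcal X_V$. An isomorphism of line bundles on the generic fibre extends to $\mathcal X_V$ as soon as it does so along the zero section. Hence each $\epsilon_x$ generates $x^*\mathcal L$, and each $\iota_z$ extends. Choose $a$ with $2w(a)=w(\eta)$. By Lemma 3.1(b), the $a\theta_z$ are sections of $[m]^*\mathcal L$. Their evaluation matrix $M$ has entries in $V$, and $a^R\delta$ is one of its minors.

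Put $\Lambda=V/\mathfrak m^PV$. The homomorphism $\mathcal O\to\Lambda$, $b\mapsto b^P$, kills $\mathfrak m$. Consequently the Frobenius twist of $\mathcal X_\Lambda$ is constant:
$$\mathcal X_\Lambda^{(P)}=X_s^{(P)}\otimes_k\Lambda.$$
Restricting the iterated Verschiebung $\mathcal X_\Lambda^{(P)}\to\mathcal X_\Lambda$ gives a homomorphism of abelian schemes
$$j:\mathcal T=T^{(P)}\otimes_k\Lambda\longrightarrow\mathcal X_\Lambda.$$
On the closed fibre, $j$ is the Verschiebung $T^{(P)}\to T$, of degree $P^t$, followed by the inclusion.

The $n$-torsion is étale, so it is determined by its closed fibre, where $T[n]\subset Y_s[n]$. Thus the image of $Y[n]$ in $\mathcal X(\Lambda)$ is a union of $n^{2(y-t)}$ cosets $x_i+j(\mathcal T[n])$. It follows that $M$ modulo $\mathfrak m^PV$ factors through
$$\bigoplus_i H^0\bigl(\mathcal T,\ j^*\tau_{x_i}^*[m]^*\mathcal L\bigr).$$
Each line bundle here is ample, with Euler characteristic $m^{2t}P^t\chi(T)$ on the closed fibre. The direct sum is therefore free of rank $R_0$ over $\Lambda$.

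Lifting the factorization gives $M=M_1+\varpi M_2$ over $V$, with $\operatorname{rank}M_1\le R_0$ and $w(\varpi)=P$. By multilinearity, every $R\times R$ minor of $M$ has valuation at least $P(R-R_0)$. Since $w(\Delta)=2w(a^R\delta)$, this proves (4.4).

**Step 4: comparison.** Let $\eta_0$ generate $\omega_{\mathcal X}$ over $\mathcal O$. Write $\Delta=b\,\eta_0^R$, with $b$ in a finite extension $K'$ of $K$. Consider the $\mathbf Q$-divisor
$$\mathfrak D=\frac{\operatorname{div}N_{K'/K}(b)}{[K':K]}+R\sum_Z\operatorname{ord}_Z(\eta_0)\,Z.$$
It has degree $Rh(X)$ and is effective by (4.3). The second term vanishes near $s$, so (4.4) gives $\operatorname{mult}_s\mathfrak D\ge2P(R-R_0)$.

The multiplicity of an effective divisor at $s$ is at most its degree: intersect it with $\dim S-1$ general members of $|\mathcal O(1)|$ through $s$. Hence
$$2P(R-R_0)\le Rh(X)<RP,$$
and $R<2R_0$. Divide by $m^{2y}$ and apply (4.2). ∎

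The following corollary replaces the period theorem of Masser and Wüstholz.

**Corollary 4.2.** *Let $0\ne H\subset X_s$ be an abelian subvariety. Let $Y\subset X$ be an abelian subvariety of minimal dimension with $H\subset Y_s$. Then*
$$\chi(Y)\le c\,\bigl(P^g\chi(H)\bigr)^g.$$
*Moreover, every $\alpha\in\operatorname{End}(X)_{\mathbf Q}$ that kills $V_\ell H$ kills $V_\ell Y$.*

*Proof.* Let $Y'\subsetneq Y$, of dimension $y'$, attain the maximum $\mu=\mu(Y)$. Put $T=Y'_s+H$. By minimality, $t=\dim T>y'$. Lemma 3.3 and (4.1) give $\chi(T)\le c\chi(Y')\chi(H)$. Substituting this and $\chi(Y)=\chi(Y')\mu^{y-y'}$ in Theorem 4.1 yields
$$\mu\le\mu^{t-y'}\le cP^g\chi(H).$$
Now use $\chi(Y)\le\mu^y$.

For the last assertion we may take $\alpha$ integral. The reduced identity component $Y''$ of $Y\cap\ker\alpha$ over $\bar K$ satisfies $V_\ell Y''\supset V_\ell H$. So $H\subset Y''_s$, and $Y''=Y$. ∎

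## 5. Endomorphism estimates

From now on $k$ is finite. In this section fix $\ell\in\{3,5\}$ different from $p$.

**Proposition 5.1.** *Let $X/K$ be principally polarized, of dimension $g\ge2$, and let $s$ be a good point with residue field $\mathbf F_Q$. Then $\operatorname{End}(X)_{\mathbf Q}$ is spanned by endomorphisms $\alpha$ with*
$$|\alpha|\le c\,\bigl(Q(1+h(X))\bigr)^{40g^6}.$$

*Proof.* Apply (F5) and Minkowski's second theorem to $\operatorname{End}(X_s)$, whose nonzero elements have norm at least 1. We get endomorphisms $\phi_1,\dots,\phi_\rho$ that form a basis of $\operatorname{End}(X_s)_{\mathbf Q}$, with
$$\rho\le4g^2,\qquad|\phi_i|^2\le cQ^{g^2}.$$
This settles the case $\dim S=0$.

Suppose $\dim S\ge1$. The column $\phi=(\phi_i)$ is a homomorphism $X_s\to X_s^\rho$. Its kernel is finite, because the identity lies in the rational span of the $\phi_i$. For the product polarization, its image $H$ satisfies
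$$\chi(H)\le\deg\Bigl(\sum\phi_i^\dagger\phi_i\Bigr)^{1/2}\le\Bigl(\sum|\phi_i|^2\Bigr)^g\le cQ^{g^3}.$$

Let $G=\operatorname{Gal}(K(X[\ell])/K)$, so $|G|\le c$. Normalize $S_{\bar k}$ in $K_1=\bar k\,K(X[\ell])$. This cover is étale above $s$; choose a point above $s$. By (F6), Corollary 4.2 applies to $X^\rho$ over $K_1$ and to $H$. By (F1) we may take $P\le cp(1+h(X))$. Since $\dim X^\rho\le4g^3$ and $p\le Q$, the resulting $Y\subset X^\rho$ satisfies
$$d:=\chi(Y)^2\le cP^{32g^6}Q^{8g^6}\le c\bigl(Q(1+h(X))\bigr)^{40g^6}.$$

Write $e=e_Y=(e_{ij})$, a matrix over $\operatorname{End}(X_{\bar K})_{\mathbf Q}$. We have $\sum|e_{ij}|^2=\operatorname{Tr}e=2\dim Y$. Hence the elements
$$\alpha_{ij}=\sum_{\sigma\in G}\sigma(d\,e_{ij})\in\operatorname{End}(X)$$
have norm at most $cd$. It remains to show that their rational span $I$ is all of $\operatorname{End}(X)_{\mathbf Q}$.

First, $I$ is a left ideal. For $a\in\operatorname{End}(X)$ there is a matrix $M_a$ with rational entries such that $a\phi=M_a\phi$, where $a$ acts diagonally. So $a-M_a$ kills $V_\ell H$, and Corollary 4.2 gives $ae=M_ae$. Summing over $G$ gives $a\alpha_{ij}\in I$.

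Suppose $I$ is proper. By semisimplicity there is $0\ne b\in\operatorname{End}(X)$ with $Ib=0$. Let $b$ act diagonally. The trace is Galois invariant, so
$$|eb|^2=\sum_i\operatorname{Tr}(b^\dagger e_{ii}b)=\frac1{d|G|}\sum_i\operatorname{Tr}(b^\dagger\alpha_{ii}b)=0.$$
Thus $eb=0$, and so $b^\dagger e=0$. On the special fibre $e\phi=\phi$, so $b^\dagger\phi_i=0$ for all $i$. The identity lies in the span of the $\phi_i$ and specialization is injective. Hence $b=0$, a contradiction. ∎

**Proposition 5.2.** *Let $E/K$ be any abelian variety of dimension $g\ge1$.*

(a) *If $s$ is good for $E$, with residue field $\mathbf F_Q$, then $\operatorname{disc}(E)\le c\,(Q(1+h(E)))^{(17g)^8}$.*

(b) *If $S$ is a curve of genus $\gamma$ over $\mathbf F_q$, then $\operatorname{disc}(E)\le(q(1+\gamma+h(E)))^{\kappa(g)}$.*

*Proof.* Put $X=(E\times E^\vee)^4$. It is principally polarized, of dimension $8g$ and height $8h(E)$. In the block decomposition of $\operatorname{End}(X)$, the lattice $\operatorname{End}(E)$ is an orthogonal direct summand for the form $\operatorname{Tr}(\alpha\beta)$. So $\operatorname{disc}(E)$ divides $\operatorname{disc}(X)$.

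(a) Apply Hadamard's inequality to a rational basis given by Proposition 5.1. The resulting exponent is at most
$$2\cdot4(8g)^2\cdot40(8g)^6=320\cdot8^8g^8\le(17g)^8.$$

(b) Let $S'$ be the smooth projective curve with function field $K'=K(X[\ell])$. By (F6), $X$ is semistable over $S'$. The minimal compactification over $\mathbf Z$ [FC, Theorem V.2.3] provides Siegel modular forms of some weight $j$, depending only on $g$, whose common zero set is the boundary.

One of these forms is nonzero at $X$. It gives a nonzero section of $\omega^j$ on $S'$ that vanishes at every point of bad reduction. So at most $b=j[K':K]h(X)$ points of $S(\bar k)$ lie below bad points.

By the Weil bound, $\#S(\mathbf F_{q^i})>b$ once $q^{i/2}\ge1+2\gamma+b$. Hence $S'$ has a good point whose residue field has order at most
$$\bigl(q(1+2\gamma+b)^2\bigr)^{[K':K]}.$$
Apply Proposition 5.1 over $K'$, and sum each resulting endomorphism over $\operatorname{Gal}(K'/K)$. These sums span $\operatorname{End}(X)_{\mathbf Q}$. Since $[K':K]\le c$, Hadamard's inequality gives (b). ∎

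## 6. Proofs of Theorems A and B

Let $\Xi_0$ be the bound of Proposition 5.2 for dimension $g$ and height $h$, using (a) for Theorem A and (b) for Theorem B. We prove (1), (2) and (4) with $\Xi_0$, and (3) with $(c\,\Xi_0)^g$. Enlarging $C(g)$ or $\kappa(g)$ then gives both theorems.

Part (2) is Proposition 5.2 for $E=A\times B$.

For an abelian variety $E$, choose a maximal order $\mathcal M\supset\operatorname{End}(E)$ and let $f$ be the index. The trace is integral on $\mathcal M$, so
$$\operatorname{disc}(E)=f^2\operatorname{disc}(\mathcal M)\ge f^2.\tag{6.1}$$
Every finitely generated $\mathcal M$-module without $\mathbf Z$-torsion is projective [R, §21].

### Proof of (1)

Let $u:A[n]\to B[n]$ be $p$-integral. Let $\Gamma$ be the graph of $-u$, and put $E=(A\times B)/\Gamma$. Then $B$ embeds in $E$.

*Claim: $h(E)=h$, and every point good for $A$ and $B$ is good for $E$.*

An isogeny of degree prime to $p$ preserves the height. It also preserves goodness, because its kernel extends to a finite étale subgroup over the normal ring $\mathcal O_{S,s}$. So we may assume that $n$ is a power of $p$.

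Let $w$ lie above a prime divisor. The isogeny $A\times B\to E$ extends to a faithfully flat map $\mathcal A_w\times\mathcal B_w\to\mathcal E_w$ of semi-abelian models. Its kernel is the flat closure of $\Gamma$, which is the graph of the extension of $-u$. Hence
$$0\to\mathcal B_w\to\mathcal E_w\to\mathcal A_w\to0$$
is exact, the last map being induced by $(x,y)\mapsto nx$. The isomorphism $\omega_E\simeq\omega_A\otimes\omega_B$ therefore respects every such $w$, and $h(E)=h$.

Now let $s$ be good for $A$ and $B$, with models $\mathcal A,\mathcal B$ over $\mathcal O_{S,s}$. The coordinate rings of $\mathcal A[n]$ and $\mathcal B[n]$ are finite free modules. The matrix of $u^*$ is integral along every divisor through $s$, so its entries lie in $\mathcal O_{S,s}$. Thus $\Gamma$ extends to a finite flat subgroup of $\mathcal A\times\mathcal B$, and the quotient is an abelian scheme extending $E$. This proves the claim.

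By the claim, $\operatorname{disc}(E)\le\Xi_0$. Consider the right ideal
$$J=\{\alpha\in\mathcal M:\alpha V_\ell E\subset V_\ell B\}.$$
The quotient $\mathcal M/J$ is torsion-free, hence projective. So $J=\varepsilon\mathcal M$ for an idempotent $\varepsilon$. By Poincaré reducibility, $J$ contains an endomorphism with image $B$, so $\varepsilon$ projects onto $V_\ell B$.

Thus $f\varepsilon$ is a homomorphism $E\to B$ that restricts to multiplication by $f$ on $B$. Its pullback to $A\times B$ has the form $(x,y)\mapsto\psi(x)+fy$ and kills $\Gamma$. This says that
$$fu=\psi|_{A[n]},\qquad\text{with }1\le f\le\Xi_0\text{ by (6.1)}.\tag{6.2}$$

We next make the factor independent of $u$ and $n$. Let $C_n$ be the group of $p$-integral homomorphisms $A[n]\to B[n]$, modulo restrictions of elements of $\operatorname{Hom}(A,B)$. Composition with the faithfully flat map $[m]:A[mn]\to A[n]$ gives a homomorphism $C_n\to C_{mn}$.

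This homomorphism is injective. Indeed, if $u\circ[m]=\psi$ on $A[mn]$, then $\psi$ kills $A[m]$. So $\psi=m\psi'$, and $u=\psi'$ on $A[n]$.

By (6.2), every element of the abelian group $\varinjlim C_n$ has order at most $\Xi_0$. Its exponent $r$ is the largest of these orders, so $r\le\Xi_0$.

Finally, put $d=(n,r)$. It kills $C_n$, so $du=\psi|_{A[n]}$ for some $\psi\in\operatorname{Hom}(A,B)$. This $\psi$ kills $A[d]$, so $\psi=d\psi'$. Since $[d]:A[n]\to A[n/d]$ is faithfully flat, $u=\psi'$ on $A[n/d]$. ∎

### Proof of (3)

Take $E=A\times B$ and $D=\operatorname{disc}(E)$. Decompose the projectors onto the two factors into orthogonal primitive idempotents of $\mathcal M$:
$$e_A=\sum\varepsilon_i,\qquad e_B=\sum\varepsilon_i'.$$
Saturated submodules of $\varepsilon_i\mathcal M$ are direct summands, so $\varepsilon_i\mathcal M_{\mathbf Q}$ is simple. The same holds for $\varepsilon_i'$. Since $A$ and $B$ are isogenous, we can number the idempotents so that $\varepsilon_i\mathcal M_{\mathbf Q}\simeq\varepsilon'_i\mathcal M_{\mathbf Q}$.

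Choose a polarization of $E$ whose Rosati involution fixes all these idempotents. A multiple of $\sum_\varepsilon\varepsilon^\vee\lambda\varepsilon$ will do, for any polarization $\lambda$.

The trace pairs the lattices $U_i=\varepsilon_i'\mathcal M\varepsilon_i$ and $U_i'=\varepsilon_i\mathcal M\varepsilon_i'$. Let $d_i\ge1$ be the absolute value of the determinant of this pairing. The sum $U_i\oplus U_i'$ is an orthogonal direct summand of $\mathcal M$, so $d_i\le\sqrt D/f$ by (6.1).

The Rosati involution interchanges the real spans of $U_i$ and $U_i'$ isometrically. Hence $d_i$ is the product of their covolumes. Minkowski's theorem gives nonzero $x_i\in U_i$ and $y_i\in U_i'$ with $|x_i||y_i|\le cd_i$.

Put $x=f\sum x_i\in\operatorname{Hom}(A,B)$ and $y=f\sum y_i\in\operatorname{Hom}(B,A)$. By Schur's lemma, $yx=f^2\sum y_ix_i$ is an isogeny of $A$. Its norm is at most $cf\sqrt D\le cD$. Therefore $x$ is an isogeny, and
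$$\deg x\le\deg(yx)\le(cD)^{2\dim A}\le(c\,\Xi_0)^g.\qquad∎$$

### Proof of (4)

Let $\ell>\Xi_0$ be prime. We may assume $\Xi_0\ge p$, so $\ell\ne p$. Let $W\subset A[\ell]$ be a Galois submodule, with quotient map $\pi:A\to A/W$.

The variety $E=A\times A/W$ has dimension $g$ and height $h$, and is good wherever $A$ is. Hence $\ell\nmid\operatorname{disc}(E)$, and the trace form on $\operatorname{End}(E)/\ell$ is nondegenerate. The radical of this algebra is a nilpotent ideal, so it lies in the kernel of the form. The algebra is therefore semisimple.

Consequently there is $\psi$ with $\pi\psi\pi\equiv\pi\pmod\ell$. Taking the appropriate block, we may assume $\psi\in\operatorname{Hom}(A/W,A)$. On $A[\ell]$, the map $\psi\pi$ is a Galois-equivariant idempotent with kernel $W$. Its image is a Galois-stable complement to $W$. ∎

## 7. Polynomial growth is necessary

**The height in (1).** Take a non-isotrivial elliptic curve $A$ over a global function field $K_0$. After a finite extension, there is a good supersingular point $s$ at which Frobenius is an integer. Let $h_0$ be the height of $A$ over this field.

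For a prime $\ell\ne p$, let $K$ be the extension cut out by the Galois action on $\mathbf P(A[\ell])$. The point $s$ splits completely, so $Q$ is unchanged, while the height becomes at most $\ell^3h_0$. Over $K$, Galois acts on $A[\ell]$ by scalars, so $\operatorname{End}(A[\ell])=M_2(\mathbf F_\ell)$. But $\operatorname{End}(A)=\mathbf Z$. Any $r$ that works for $(A,A)$ is therefore divisible by $\ell$, and $r\ge(h(A)/h_0)^{1/3}$.

**The residue field in (1).** For large $p$, choose a prime $\ell$ between $\sqrt p/2$ and $\sqrt p$. By Deuring's theorem there are elliptic curves $A,B$ over $\mathbf F_p$ whose numbers of points are distinct multiples of $\ell$. Then $\operatorname{Hom}(A,B)=0$ and $\operatorname{Hom}(A[\ell],B[\ell])\ne0$. So $r\ge\sqrt Q/2$.

**The height in (3), over a fixed field.** For a non-isotrivial elliptic curve $A$ and $B=A^{(p^a)}$, the minimal isogeny degree is $p^a$, while $h=(1+p^a)h(A)$.
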